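\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cheeger Constants of Locally Symmetric Spaces]
{Cheeger Constants of Large Locally Symmetric Spaces: the Random Wave Approach}
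\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cheeger Constant, Locally Symmetric Spaces, Random Waves}

\begin{document}

\begin{abstract}
We show that the Cheeger constant of a locally symmetric manifold of large volume is less than $1/\sqrt{2\pi}$ times that of its universal cover. This holds for every symmetric space of noncompact type, with no assumption on the injectivity radius. It extends to all dimensions and ranks the gap found by Budzinski, Curien and Petri for hyperbolic surfaces, with a smaller constant. The factor is optimal up to $\sqrt{\pi/2}$: for arithmetic quotients of $\SL_\ell(\R)/\SO(\ell)$ attached to division algebras of large prime degree, the ratio is at least $1/\pi-o(1)$. In the same manifolds, sets of small relative volume expand at asymptotically the full rate of the symmetric space. The upper bound comes from Gaussian random waves of finite range. It also applies under a lower Ricci bound, to covers of an arbitrary closed manifold, and to the $p$-Laplacian for $1<p<2$.
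\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The finite volume quotients of a symmetric space can have a spectral gap nearly as large as the bottom of the spectrum of the space itself. This paper asks whether the same is possible for isoperimetry, and if not, how much must be lost. We prove that a fixed proportion is always lost, and that the unavoidable loss stays bounded along suitable sequences of spaces of growing dimension. The sets with small boundary are excursion sets of Gaussian fields (Section \ref{sec:functionals}). The estimates in the opposite direction come from comparison inequalities for isoperimetric regions (Section \ref{sec:tubes}).

\subsection{First definitions}
Let $M$ be a complete connected Riemannian manifold of dimension $n\geq2$ and finite volume. We write $m$ for the volume measure and $\Per$ for the perimeter, both divided by $\vol M$. For $0<v\leq 1/2$, set
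\[
h_v(M)=\inf\Big\{\frac{\Per(A)}{m(A)}:0<m(A)\leq v\Big\}.
\]
The \emph{Cheeger constant} of $M$ is $h(M)=h_{1/2}(M)$.

Let $X$ be a symmetric space of noncompact type. Its Cheeger constant $h(X)$ is the infimum of the ratio of boundary area to volume over bounded smooth domains. For instance, $h(\HH^n)=n-1$. An \emph{$X$-manifold} is a complete connected manifold of finite volume with universal cover $X$. Our object of study is
\[
\Theta(X)=\lim_{V\to\infty}\ \sup\Big\{\frac{h(M)}{h(X)}: M\text{ is an $X$-manifold},\ \vol M\geq V\Big\}.
\]

\begin{remark}
Testing on large balls gives $\Theta(X)\leq1$, see Lemma \ref{lem:balls}. For hyperbolic spaces this also follows from the inequalities of Cheeger \cite{Cheeger} and Cheng \cite{Cheng}.
\end{remark}

\subsection{Motivation and background}
The Cheeger constant of a large regular graph is asymptotically at most half that of the regular tree, by work of Bollob\'as \cite{Bollobas} and Alon \cite{Alon}. Brooks and Zuk \cite{BZ} studied the corresponding problem for hyperbolic surfaces, where a conjectural decomposition would give the factor $1/2$. Wright and Lipnowski conjectured that $\Theta(\HH^2)<1$, and Budzinski, Curien and Petri \cite{BCP} proved this in the form
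\[
\Theta(\HH^2)\leq 2/\pi=0.636\ldots
\]
The spectral problem behaves differently: Hide and Magee \cite{HM} found closed surfaces of growing genus with $\lambda_1\to1/4$.

The proof in \cite{BCP} colors the cells of a Poisson--Voronoi tessellation at random, and treats short geodesics by planar geometry. The limiting tessellations have since been studied in every $\HH^n$ \cite{DCELU}. We know of no earlier bound below $1$ on $\Theta(X)$ that covers all symmetric spaces, nor of a two-sided estimate for the best such bound.

The ideas we use have several precedents. Cutting a space by the sign of a Gaussian field is the hyperplane rounding of Goemans and Williamson \cite{GW}. Gaussian waves were used for optimization on graphs of large girth in \cite{CGHV} and, for bisections, by Lyons \cite{Lyons}. Gaspers \cite{Gaspers} recently applied Gaussian sweeps to general sparse graphs. Our covariance kernels are truncations of the maps into a Hilbert sphere of Besson, Courtois and Gallot \cite{BCG}. For lower bounds we follow the method of Gromov \cite{Gromov} and Buser \cite{Buser}, reducing to a Sturm--Liouville problem as in \cite{Benson}.

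\subsection{Main contributions}
Put
\begin{equation}\label{eq:cn}
c_n=\frac{\Gamma(\frac{n+1}2)}{\sqrt{\pi n}\,\Gamma(\frac n2)}<\frac1{\sqrt{2\pi}}.
\end{equation}
Our results, stated in full in Section \ref{sec:functionals}, are the following.
\begin{itemize}
\item[(a)] For every $X$ of dimension $n$, we have $\Theta(X)\leq c_n$ (Theorem \ref{thm:upper}). In particular,
\[
\Theta(\HH^2)\leq\frac1{2\sqrt2}=0.353\ldots,\qquad \Theta(\HH^3)\leq\frac2{\pi\sqrt3}=0.367\ldots
\]
The same factor applies to all large manifolds with $\Ric\geq-(n-1)$, and to covers of any closed manifold.
\item[(b)] Explicit arithmetic manifolds come close to this bound (Theorem \ref{thm:lower}), so that
\begin{equation}\label{eq:main}
0.318\ldots=\frac1\pi\ \leq\ \sup_X\Theta(X)\ \leq\ \frac1{\sqrt{2\pi}}=0.398\ldots
\end{equation}
\item[(c)] In those manifolds the loss is confined to large sets: $h_v(M)/h(X)$ is close to $1$ when $v$ is small and the rank and volume are large.
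\item[(d)] The analogue of Cheng's bound for the $p$-Laplacian fails to be asymptotically sharp for every $1<p<2$ (Proposition \ref{prop:plap}).
\end{itemize}

\begin{remark}
We do not determine the supremum in \eqref{eq:main}, nor the value of $\Theta(X)$ for any single $X$. Our lower bounds concern spaces of high rank. They do not decide whether $\Theta(\HH^n)$ stays away from zero as $n\to\infty$.
\end{remark}

\subsection{Structure}
Section \ref{sec:geometry} constructs the random waves. Section \ref{sec:functionals} estimates their integral functionals and proves the main theorems, assuming two comparison inequalities. These are established in Section \ref{sec:tubes}. The Appendix collects the arithmetic input.

\subsection{Notation}
The symbols $Z,Z_1,Z_2,\dots$ denote independent standard Gaussian variables, and $\omega_n$ is the volume of the unit ball of $\R^n$. For $p\geq1$ we set
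\begin{equation}\label{eq:lambdap}
\lambda_{1,p}(M)=\inf\frac{\int|\nabla f|^p\,dm}{\inf_{c\in\R}\int|f-c|^p\,dm},
\end{equation}
the infimum being over nonconstant $f\in W^{1,p}(M)$. Thus $\lambda_{1,2}=\lambda_1$ is the spectral gap of the Laplacian, and $\lambda_{1,1}=h$ by the coarea formula.

\section{Volume Growth and Random Waves}\label{sec:geometry}

\subsection{Growth of spheres}
Let $J_x(r,\theta)$ be the volume density in geodesic polar coordinates at $x$, set to zero beyond the cut locus. Write $a_x(r)=\int_{S^{n-1}}J_x(r,\theta)\,d\theta$. Given $H>0$, we say that a complete manifold has \emph{growth rate at most $H$} if, for every $x$,
\begin{equation}\label{eq:growth}
g_x(r):=r^{1-n}e^{-Hr}a_x(r)\quad\text{is non-increasing on }(0,\infty).
\end{equation}
Since $g_x(0+)=n\omega_n$, this implies
\begin{equation}\label{eq:ballvol}
\vol B(x,r)\leq\omega_nr^ne^{Hr}.
\end{equation}

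\begin{lemma}\label{lem:balls}
If \eqref{eq:growth} holds, then $a_x(R)\leq(H+n/R)\vol B(x,R)$ for all $R>0$. Consequently, for fixed $n,H,v$, one has $h_v(M)\leq H+o(1)$ as $\vol M\to\infty$.
\end{lemma}

\begin{proof}
On $[0,R]$ we have $(r^ne^{Hr})'\leq(n+HR)r^{n-1}e^{Hr}$. Hence
\[
\vol B(x,R)\geq g_x(R)\int_0^Rr^{n-1}e^{Hr}dr\geq\frac{g_x(R)R^ne^{HR}}{n+HR}=\frac{R\,a_x(R)}{n+HR}.
\]
For almost every $R$, the boundary area of $B(x,R)$ is $a_x(R)$. By \eqref{eq:ballvol}, balls of bounded radius have $m$-measure at most $v$ once $\vol M$ is large.
\end{proof}

For a symmetric space $X$, let $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$ be the half sum of the positive restricted roots, counted with multiplicity. The next facts are classical.

\begin{lemma}\label{lem:examples}
\begin{enumerate}
\item If $\Ric\geq-(n-1)$, the growth rate is at most $n-1$.
\item One has $h(X)=2|\rho|$, and every $X$-manifold has growth rate at most $h(X)$.
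\end{enumerate}
\end{lemma}

\begin{proof}
The function $t\mapsto e^{-t}\sinh(t)/t$ decreases on $(0,\infty)$. Together with Bishop's monotonicity of $J_x/\sinh^{n-1}$, this gives (1).

In $X$, after rotating $\theta$ into the closed positive chamber,
\[
J(r,\theta)=r^{n-1}\prod_{\alpha>0}\Big(\frac{\sinh r\alpha(\theta)}{r\alpha(\theta)}\Big)^{m_\alpha},
\qquad \sum_{\alpha>0}m_\alpha\alpha(\theta)\leq2|\rho|.
\]
So $r^{1-n}e^{-2|\rho|r}J(r,\theta)$ is non-increasing. Passing to a quotient only truncates this function at the cut distance. Thus $X$ and its quotients have growth rate at most $2|\rho|$, and large balls give $h(X)\leq2|\rho|$. Conversely, a Busemann function $b$ in the direction of $\rho$ has $|\nabla b|=1$ and $\operatorname{div}\nabla b=2|\rho|$. The divergence theorem then gives $h(X)\geq2|\rho|$.
\end{proof}

\subsection{Covariance kernels}
A \emph{$(K,\eps)$-kernel} on $M$ is a $C^1$ map $\Phi$ from $M$ to the unit sphere of $L^2(M)$ such that
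\[
\sup_x\|d\Phi_x\|_{\rm HS}\leq K,\qquad
(m\otimes m)\{(x,y):\langle\Phi(x),\Phi(y)\rangle\neq0\}\leq\eps .
\]
Here $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

\begin{proposition}\label{prop:kernel}
\begin{enumerate}
\item Let $M$ have growth rate at most $H$. For each $R>0$, it carries a $(K,\eps)$-kernel with
\[
K=\frac H2+\frac{n+1}R,\qquad \eps=\frac{\omega_n(2R)^ne^{2HR}}{\vol M}.
\]
\item Let $N$ be a closed manifold whose universal cover $\widetilde N$ has volume entropy $H$, and let $K>H/2$, $\eps>0$. Every connected finite cover of $N$ of large enough degree carries a $(K,\eps)$-kernel.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi$ be continuous on $[0,\infty)$, smooth on $[0,R]$, positive on $[0,R)$ and zero afterwards. Define
\[
k_x(y)=\varphi(d(x,y)),\qquad \Phi(x)=k_x/\|k_x\|,
\]
with norms taken for the unnormalized volume. The functions $x\mapsto k_x(y)$ are uniformly Lipschitz. They are smooth near a given $x$ unless $y$ lies in the null set formed by $x$, its cut locus and the sphere of radius $R$. By dominated convergence, $x\mapsto k_x$ is a $C^1$ map into $L^2(M)$, and its differential has Hilbert--Schmidt norm $\|\varphi'(d(x,\cdot))\|$. The differential of $\Phi$ is obtained from it by projecting orthogonally to $k_x$ and dividing by $\|k_x\|$. Hence
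\begin{equation}\label{eq:energy}
\|d\Phi_x\|_{\rm HS}\leq\|\varphi'(d(x,\cdot))\|\,/\,\|k_x\|.
\end{equation}
Moreover, $\langle\Phi(x),\Phi(y)\rangle=0$ when $d(x,y)\geq2R$. So we may take $\eps=\sup_xm(B(x,2R))$.

(1) Choose $\varphi(r)=e^{-Hr/2}(R-r)_+$, so that $|\varphi'|=\frac H2\varphi+e^{-Hr/2}$ on $[0,R)$. By \eqref{eq:energy} and the triangle inequality,
\[
\|d\Phi_x\|_{\rm HS}\leq\frac H2+
\Bigg(\frac{\int_0^Rg_x(r)r^{n-1}dr}{\int_0^R(R-r)^2g_x(r)r^{n-1}dr}\Bigg)^{1/2}.
\]
Both $g_x$ and $(R-r)^2$ are non-increasing. By Chebyshev's integral inequality, the fraction is at most its value for constant $g_x$, namely
\[
\frac{(n+1)(n+2)}{2R^2}\leq\frac{(n+1)^2}{R^2}.
\]
The value of $\eps$ comes from \eqref{eq:ballvol}.

(2) Fix $H<s<2K$ and choose $\varphi(r)=(e^{-sr/2}-e^{-sR/2})_+$. On $[0,R)$ we have $|\varphi'|=\frac s2(\varphi+e^{-sR/2})$. Let $W(R)$ be the largest volume of an $R$-ball in $\widetilde N$. Unit balls of the cover project onto unit balls of $N$. So for $R\geq2$ we have $\|k_x\|\geq c>0$, where $c$ depends only on $N$ and $s$. Thus
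\[
\|d\Phi_x\|_{\rm HS}\leq\frac s2\Big(1+c^{-1}\sqrt{e^{-sR}W(R)}\Big).
\]
This is less than $K$ for large $R$. Fix such an $R$. Then $W(2R)/\vol M\leq\eps$ for covers $M$ of large degree.
\end{proof}

\subsection{Random waves of finite range}
Fix a $(K,\eps)$-kernel $\Phi$ and an orthonormal basis $(e_i)$ of $L^2(M)$. The associated \emph{random wave} is
\begin{equation}\label{eq:wave}
u(x)=\sum_{i\geq1}Z_i\langle\Phi(x),e_i\rangle .
\end{equation}
The squared $W^{1,2}(M,m)$ norms of the coefficients sum to at most $1+K^2$. So the series converges in $L^2(\PP;W^{1,2})$, and $u\in W^{1,2}(M)$ almost surely. Its covariance is $C(x,y)=\langle\Phi(x),\Phi(y)\rangle$.

For $1\leq p\leq2$, put
\[
\gamma_{n,p}=\E\Big[\Big(\frac{Z_1^2+\dots+Z_n^2}n\Big)^{p/2}\Big].
\]
By Jensen's inequality $\gamma_{n,p}\leq1$, strictly if $p<2$. The mean of the chi distribution gives $\gamma_{n,1}=\sqrt{2\pi}\,c_n$, which proves the inequality in \eqref{eq:cn}.

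\begin{lemma}\label{lem:gradient}
For almost every $x$, the variable $u(x)$ is standard Gaussian and independent of $\nabla u(x)$. Moreover, $\E|\nabla u(x)|^p\leq\gamma_{n,p}K^p$ for $1\leq p\leq2$.
\end{lemma}

\begin{proof}
The pair $(u(x),\nabla u(x))$ is centered and jointly Gaussian. Since $\|\Phi\|=1$, we have $\var u(x)=1$ and $\langle\Phi,d\Phi\rangle=0$, which gives independence. The eigenvalues $s_1,\dots,s_n$ of the covariance of $\nabla u(x)$ sum to $\|d\Phi_x\|^2_{\rm HS}\leq K^2$. The function
\[
(s_1,\dots,s_n)\mapsto\E\Big(\sum_is_iZ_i^2\Big)^{p/2}
\]
is concave, symmetric and increasing. It is therefore at most its value at $s_1=\dots=s_n=K^2/n$.
\end{proof}

\begin{remark}
The field is built from the distance of $M$ itself, and is never compared with a field on the universal cover. For this reason cusps and short geodesics need no separate treatment.
\end{remark}

\section{Integral Functionals and Isoperimetric Bounds}\label{sec:functionals}

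\subsection{Variance of integral functionals}

\begin{lemma}\label{lem:variance}
Let $u$ be the wave \eqref{eq:wave} and assume $\E\,G(Z)^2<\infty$. Then $\int G(u)\,dm$ has mean $\E\,G(Z)$ and variance at most $\eps\var G(Z)$.
\end{lemma}

\begin{proof}
Let $b_q$ be the coefficients of $G$ in the orthonormal Hermite basis. The Wiener chaos expansion gives
\[
\var\int G(u)\,dm=\sum_{q\geq1}b_q^2\iint C(x,y)^q\,dm(x)\,dm(y).
\]
Each double integral is at most $\eps$, because $|C|\leq1$ and $C$ vanishes outside a set of measure at most $\eps$.
\end{proof}

\subsection{First application: Cheeger constants}

\begin{theorem}\label{thm:upper}
Let $M$ have dimension $n$ and growth rate at most $H$. As $\vol M\to\infty$,
\begin{equation}\label{eq:upper}
h(M)\leq c_nH+O_{n,H}\Big(\frac1{\log\vol M}\Big).
\end{equation}
This applies with $H=n-1$ when $\Ric\geq-(n-1)$, and with $H=h(X)$ to all $X$-manifolds. In particular, $\Theta(X)\leq c_n$.

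If $M_j$ are connected covers of a closed $n$-manifold of volume entropy $H$, with degrees finite and tending to infinity, then $\limsup_jh(M_j)\leq c_nH$.
\end{theorem}

\begin{proof}
We first show that a $(K,\eps)$-kernel on $M$ implies
\begin{equation}\label{eq:key}
(1-\sqrt\eps)\,h(M)\leq2c_nK .
\end{equation}
For $\delta>0$, let $u_\delta=\max(-1,\min(1,u/\delta))$. Its gradient is $\delta^{-1}\one_{|u|<\delta}\nabla u$. By Lemma \ref{lem:gradient},
\[
\E\int|\nabla u_\delta|\,dm\leq\frac{\PP(|Z|<\delta)}\delta\,\gamma_{n,1}K\leq\sqrt{\frac2\pi}\,\gamma_{n,1}K=2c_nK .
\]
Write $D(f)=\inf_c\int|f-c|\,dm$. By \eqref{eq:lambdap} with $p=1$, we get $h(M)\,\E D(u_\delta)\leq2c_nK$.

As $\delta\to0$, the field $u_\delta$ tends to $\sgn u$ in $L^1(\PP\otimes m)$, and $D$ is $1$-Lipschitz on $L^1(m)$. Since $\sgn u=\pm1$ almost everywhere,
\[
D(\sgn u)=1-\Big|\int\sgn u\,dm\Big| .
\]
Its expectation is at least $1-\sqrt\eps$ by Lemma \ref{lem:variance}. This proves \eqref{eq:key}.

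Now use Proposition \ref{prop:kernel}(1) with $R=(\log\vol M)/(4H)$. Then $\eps=\omega_n(2R)^n(\vol M)^{-1/2}$ and $K=H/2+(n+1)/R$, which gives \eqref{eq:upper}. The two special cases follow from Lemma \ref{lem:examples}. The statement on covers follows from \eqref{eq:key} and Proposition \ref{prop:kernel}(2).
\end{proof}

\begin{remark}
The bottom of the spectrum of $X$ is $|\rho|^2=h(X)^2/4$. By Theorem \ref{thm:upper}, Cheeger's inequality $\lambda_1\geq h^2/4$ certifies less than a fraction $1/(2\pi)$ of this value on every large $X$-manifold.
\end{remark}

\subsection{Second application: the \texorpdfstring{$p$}{p}-Laplacian}
Under a growth rate $H$, Cheng's method of test functions on disjoint balls leads to the asymptotic bound $(H/p)^p$ for $\lambda_{1,p}$; see \cite{Matei} for the case of a Ricci bound. For $p=2$, it is attained by hyperbolic surfaces \cite{HM}. For $1<p<2$, it is never attained in the large volume limit.

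\begin{proposition}\label{prop:plap}
Let $1<p<2$. If $M_j$ have dimension $n$, growth rate at most $H$ and volume tending to infinity, then
\[
\limsup_j\lambda_{1,p}(M_j)\leq\frac{\gamma_{n,p}}{\E|Z|^p}\Big(\frac H2\Big)^p<\Big(\frac Hp\Big)^p .
\]
\end{proposition}

\begin{proof}
Take waves $u=u_j$ with $K_j\to H/2$ and $\eps_j\to0$. Let $G(t)=\sgn(t)|t|^{p-1}$, let $p'$ be the conjugate exponent, and denote $m$-averages by a bar. For each $c\in\R$, pair $u-c$ with $G(u)-\overline{G(u)}$. H\"older's inequality gives
\[
\inf_c\|u-c\|_{L^p(m)}\geq
\frac{\overline{|u|^p}-\overline u\ \overline{G(u)}}
{\big(\overline{|u|^p}\big)^{1/p'}+\big|\overline{G(u)}\big|}.
\]
By Lemma \ref{lem:variance}, the right side tends in probability to $\|Z\|_p$. Hence
\[
\liminf_j\E\inf_c\int|u-c|^p\,dm\geq\E|Z|^p.
\]
The first inequality now follows from \eqref{eq:lambdap} and Lemma \ref{lem:gradient}.

For the second, it suffices to show $\|Z\|_p>p/2$. Put $x=2/p\in(1,2)$. Interpolating $\|Z\|_2=1$ between $\|Z\|_p$ and $\|Z\|_4=3^{1/4}$ gives
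\[
\|Z\|_p\geq3^{-(x-1)/2}>2^{-(x-1)}\geq1/x .\qedhere
\]
\end{proof}

\subsection{Arithmetic manifolds with nearly optimal expansion}\label{ssec:arith}
We use two families of closed manifolds. In both, $\Gamma(q)$ is the group of elements of reduced norm one in a maximal order that are congruent to $1$ modulo an integer $q\geq3$. These groups are torsion-free cocompact lattices, and their covolume tends to infinity with $q$.
\begin{itemize}
\item[(i)] Let $\ell\geq5$ be prime, and fix a central division algebra of degree $\ell$ over $\Q$. It splits over $\R$ because $\ell$ is odd. Put $X_\ell=\SL_\ell(\R)/\SO(\ell)$ and $M_{\ell,q}=\Gamma(q)\backslash X_\ell$.
\item[(ii)] Fix a totally real field of degree $d\geq5$, and a quaternion division algebra over it that splits at every real place. Put $M'_{d,q}=\Gamma(q)\backslash(\HH^2)^d$. Note that $h((\HH^2)^d)=\sqrt d$.
\end{itemize}

\begin{theorem}\label{thm:lower}
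For every $q\geq3$,
\begin{equation}\label{eq:lower}
\frac{h(M_{\ell,q})}{h(X_\ell)}\geq\frac1\pi-\frac{37}{\ell^2-4},
\qquad
\frac{h(M'_{d,q})}{\sqrt d}\geq0.31-\frac{13}d .
\end{equation}
Moreover, for each $\delta>0$ there are $v>0$ and $\ell_0$ such that
\begin{equation}\label{eq:small}
h_v(M_{\ell,q})\geq(1-\delta)\,h(X_\ell)\qquad\text{for all primes $\ell\geq\ell_0$ and all $q\geq3$}.
\end{equation}
\end{theorem}

Theorems \ref{thm:upper} and \ref{thm:lower} together give \eqref{eq:main}. By Lemma \ref{lem:balls}, the factor $1-\delta$ in \eqref{eq:small} cannot be replaced by any number greater than $1$.

The proof rests on the next statement, which is proved in Section \ref{sec:tubes}.

\begin{proposition}\label{prop:reverse}
Let $M$ be closed and connected, with $\Ric\geq-\kappa$ for some $\kappa>0$. Write $h=h(M)$ and $\lambda_1=\lambda_1(M)$. Then
\begin{equation}\label{eq:rev1}
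h+\frac\kappa h\geq\frac2\pi\sqrt{\lambda_1}.
\end{equation}
If $L>1$ and $0<v\leq1/(2L)$, then also
\begin{equation}\label{eq:rev2}
h_v(M)+\frac{\kappa\log L}h\geq2\sqrt{\lambda_1}\,\Big(\frac{1-Lv}{1+4\pi^2/\log^2L}\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{remark}
Thin flat tori show that the constant $2/\pi$ in \eqref{eq:rev1} cannot be increased. The same constant occurs in the reverse Cheeger inequality for convex sets \cite{Parini,Brasco}. The heat semigroup estimate of De Ponti and Mondino \cite{DPM} has the constant $0.565\ldots$ in the limit $\kappa/\lambda_1\to0$. It would give $0.282\ldots$ in place of $1/\pi$ in \eqref{eq:main}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Ledoux \cite{Ledoux} proved that $\Ric\geq-\kappa$ implies $\lambda_1\leq\max(6\sqrt\kappa\,h,\,36h^2)$. Thus
\begin{equation}\label{eq:ledoux}
h\geq\sqrt{\lambda_1}/6\qquad\text{whenever }\lambda_1\geq\kappa .
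\end{equation}

Give $X_\ell$ the metric $|Y|^2=\operatorname{tr}Y^2$ on traceless symmetric matrices. If $Y$ has eigenvalues $y_i$, then
\[
\Ric(Y,Y)=-\sum_{i<j}(y_i-y_j)^2=-\ell|Y|^2 .
\]
So $\kappa=\ell$, while $|\rho|^2=\ell(\ell^2-1)/12$. By Proposition \ref{prop:gap},
\[
\lambda_1(M_{\ell,q})\geq\Lambda:=|\rho|^2-\frac\ell4=\frac{\ell(\ell^2-4)}{12}\geq\kappa .
\]
Using \eqref{eq:ledoux} and $h(X_\ell)=2|\rho|$, we obtain
\begin{equation}\label{eq:numbers}
2\sqrt{\lambda_1}\geq\Big(1-\frac3{\ell^2-1}\Big)h(X_\ell),
\qquad
\frac\kappa h\leq\frac{6\ell}{\sqrt\Lambda}=\frac{72\sqrt\Lambda}{\ell^2-4}\leq\frac{36\,h(X_\ell)}{\ell^2-4}.
\end{equation}
Inserting \eqref{eq:numbers} in \eqref{eq:rev1} proves the first bound in \eqref{eq:lower}. To get \eqref{eq:small}, insert \eqref{eq:numbers} in \eqref{eq:rev2}. Then choose $L$ large, next $v$ small, and finally $\ell_0$ large.

For $M'_{d,q}$ we have $\kappa=1$ and $\lambda_1\geq975d/4096\geq1$. So \eqref{eq:rev1} and \eqref{eq:ledoux} give
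\[
h\geq\frac{\sqrt{975}}{32\pi}\sqrt d-\frac{384}{\sqrt{975\,d}}\geq0.31\sqrt d-\frac{13}{\sqrt d}.\qedhere
\]
\end{proof}

\section{Isoperimetric Regions and their Tubes}\label{sec:tubes}

Throughout this section, $M$ is closed and connected with $\Ric\geq-\kappa$, and $h=h(M)$.

\subsection{The law of the signed distance}
The infimum defining $h_v(M)$ is attained. Indeed, $\Per(A)/m(A)\to\infty$ as $m(A)\to0$, sets of bounded perimeter form a compact family in $L^1$, and the perimeter is lower semicontinuous. A minimizer $A$ has least perimeter among sets of its volume.

We use the standard regularity theory for such sets, see \cite{Morgan} and \cite[Appendix C]{Gromov}. The set $A$ may be taken open. Its boundary consists of a smooth hypersurface $\Sigma$ of constant mean curvature and a closed set of Hausdorff dimension at most $n-8$. Every point of $\partial A$ that is nearest to some point of $M\setminus\partial A$ belongs to $\Sigma$.

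Let $\eta$ be the sum of the principal curvatures of $\Sigma$. We choose its sign so that a variation supported in $\Sigma$ which changes $m(A)$ by $\delta$ changes $\Per(A)$ by $\eta\delta+o(\delta)$. Put
\[
a=m(A),\qquad r(x)=d(x,A)-d(x,M\setminus A),\qquad F(t)=m\{r<t\}.
\]
Then $|\nabla r|=1$ almost everywhere, and $F(0)=a$.

\begin{lemma}\label{lem:tube}
The function $F$ has a bounded density $w$. For almost every $t$,
\begin{equation}\label{eq:tube}
h\min\big(F(t),1-F(t)\big)\leq w(t)\leq\Per(A)+\eta\big(F(t)-a\big)+\kappa\int_0^t\tau w(\tau)\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\Sigma$, let $I_y\ni0$ be the interval of times at which the outward normal geodesic through $y$ realizes the distance to $\partial A$. Let $j(y,t)$ be the Jacobian of the normal exponential map. Since nearest points are regular, integration in normal coordinates \cite{HK} gives
\[
w(t)=\frac1{\vol M}\int_\Sigma j(y,t)\one_{t\in I_y}\,dy .
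\]
We have $j(y,0)=1$ and $\partial_t\log j(y,0)=\eta$. In the interior of $I_y$, the traced Riccati equation gives $\partial_t^2\log j\leq\kappa$. It follows that $w(t)e^{-\eta t-\kappa t^2/2}$ is at most $\Per(A)$, non-decreasing for $t<0$, and non-increasing for $t>0$.

In particular, $w$ is bounded and has bounded variation. As measures,
\[
dw\leq(\eta+\kappa t)w\,dt\ \text{ on }(0,\infty),\qquad
dw\geq(\eta+\kappa t)w\,dt\ \text{ on }(-\infty,0).
\]
Integrating between $0$ and $t$ gives the upper bound in both cases.

By the coarea formula, $w(t)=\Per\{r<t\}$ for almost every $t$. The lower bound then follows from the definition of $h$.
\end{proof}

Since $F$ is continuous, $F(r)$ is uniformly distributed on $[0,1]$ under $m$. Both test functions below are functions of $F(r)$.

\subsection{A one-dimensional model}

\begin{lemma}\label{lem:model}
Let $b>|\eta|$ and $\psi(s)=b/2+\eta(s-1/2)$. There is a smooth function $U\neq0$ on $[0,1]$ with
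\[
\int_0^1U\,ds=0,\qquad\int_0^1\psi^2\,U'^2\,ds\leq\frac{\pi^2b^2}4\int_0^1U^2\,ds .
\]
\end{lemma}

\begin{proof}
If $\eta=0$, take $U(s)=\cos\pi s$. Otherwise put $y=|\eta|/b\in(0,1)$ and change variable by $dt=ds/\psi$. Then $\psi=\psi(0)e^{\eta t}$ on an interval $[0,T]$, where
\[
T=\frac2{|\eta|}\operatorname{artanh}y\geq\frac2b\Big(1+\frac{y^2}3\Big).
\]
The two quadratic integrals become $\int(\partial_tU)^2\psi\,dt$ and $\int U^2\psi\,dt$.

Take for $U$ the Neumann eigenfunction of $-\partial_t^2-\eta\partial_t$ whose derivative is $e^{-\eta t/2}\sin(\pi t/T)$. It has mean zero for $\psi\,dt=ds$, and its eigenvalue is $\eta^2/4+\pi^2/T^2$. Since $(1+y^2/3)^{-2}\leq1-y^2/4$ for $0\leq y\leq1$,
\[
\frac{\eta^2}4+\frac{\pi^2}{T^2}\leq\frac{b^2}4\Big(y^2+\pi^2-\frac{\pi^2y^2}4\Big)\leq\frac{\pi^2b^2}4 .\qedhere
\]
\end{proof}

\subsection{Sets of arbitrary volume}

\begin{proof}[Proof of \eqref{eq:rev1}]
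Let $A$ attain $h$, so that $a\leq1/2$ and $\Per(A)=ha$. A variation of volume $\delta$, of either sign, must satisfy
\[
ha+\eta\delta+o(\delta)\geq h(a-|\delta|).
\]
Hence $|\eta|\leq h$.

We claim that the integral in \eqref{eq:tube} is at most $a/h$ whenever $F(t)\leq2a$. For $\tau>0$ we have $F(\tau)\geq a$, and thus $\min(F,1-F)\geq2a-F$. So, for $t>0$, the lower bound in \eqref{eq:tube} gives
\[
\int_0^t\tau w\,d\tau=\int_0^t\big(F(t)-F(\tau)\big)d\tau\leq\int_0^t\big(2a-F(\tau)\big)d\tau\leq\frac1h\int_0^tw\,d\tau\leq\frac ah .
\]
For $t<0$, in the same way,
\[
\int_0^t\tau w\,d\tau=\int_t^0\big(F(\tau)-F(t)\big)d\tau\leq\frac1h\int_t^0w\,d\tau\leq\frac ah .
\]

Set $b=h+\kappa/h>|\eta|$, and take $\psi$ and $U$ from Lemma \ref{lem:model}. By the claim and \eqref{eq:tube},
\[
\frac{w(t)}{2a}\leq\psi\Big(\frac{F(t)}{2a}\Big)\qquad\text{for almost every $t$ with }F(t)\leq2a .
\]
Consider the Lipschitz function $f=U\big(\min(1,F(r)/(2a))\big)$. It satisfies
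\[
\int|\nabla f|^2dm\leq2a\int_0^1\psi^2U'^2\,ds,\qquad
\inf_c\int(f-c)^2dm\geq2a\int_0^1U^2\,ds .
\]
The second inequality is obtained by restricting the integral to $\{F(r)\leq2a\}$. Therefore $\lambda_1\leq\pi^2b^2/4$, which is \eqref{eq:rev1}.
\end{proof}

\subsection{Sets of small volume}

\begin{proof}[Proof of \eqref{eq:rev2}]
Let $A$ attain $h_v=h_v(M)$, so that $a\leq v$ and $\Per(A)=h_va$. Variations that shrink $A$ are admissible, and they give $\eta\leq h_v$.

Let $t>0$ satisfy $F(t)\leq La$. Since $La\leq1/2$, we have $F'\geq hF$ almost everywhere on $(0,t)$. Hence $t\leq(\log L)/h$. The integral in \eqref{eq:tube} is at most $tF(t)$, so for almost every such $t$,
\[
w(t)\leq bF(t),\qquad b:=h_v+\frac{\kappa\log L}h .
\]

Define
\[
U(s)=s^{-1/2}\sin\Big(\frac{\pi\log(s/a)}{\log L}\Big)\quad\text{for }a\leq s\leq La,
\]
and $U=0$ elsewhere. The substitution $s=ae^y$ shows that
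\[
\int s^2U'^2\,ds=\Big(\frac14+\frac{\pi^2}{\log^2L}\Big)\int U^2\,ds .
\]
The Lipschitz function $f=U(F(r))$ vanishes outside a set of measure at most $Lv$. By the Cauchy--Schwarz inequality, its variance is at least $(1-Lv)\int f^2dm$. Consequently
\[
\lambda_1(1-Lv)\int f^2dm\leq\int|\nabla f|^2dm\leq b^2\Big(\frac14+\frac{\pi^2}{\log^2L}\Big)\int f^2dm ,
\]
which is \eqref{eq:rev2}.
\end{proof}

\appendix

\section{Spectral Gaps of Arithmetic Quotients}

\subsection{Results from the theory of automorphic forms}
Let $D$ be one of the division algebras of Section \ref{ssec:arith}. Its degree $k$ is a prime, either $\ell$ or $2$. Central characters are taken to be unitary. We use the following theorems.
\begin{itemize}
\item[(A1)] Every irreducible automorphic representation of $\SL_1(D)$ occurs in the restriction of an automorphic representation of $D^\times$ \cite[Chapter 4]{HS}.
\item[(A2)] Every automorphic representation of $D^\times$ transfers to the discrete spectrum of $\GL_k$, with the same local components at the places where $D$ splits \cite{JL,Badulescu}.
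\item[(A3)] For prime $k$, the discrete spectrum of $\GL_k$ consists of characters and cuspidal representations \cite{MW}.
\item[(A4)] Let a cuspidal representation of $\GL_k$ be spherical at a real place, up to a character twist, with parameters $\mu_1,\dots,\mu_k$ there. Over $\Q$, one has $|\operatorname{Re}\mu_i|\leq1/2$ \cite{LRS}. For $k=2$, over any number field, one has $|\operatorname{Re}\mu_i|\leq7/64$ \cite{BB}.
\end{itemize}

\subsection{Consequences for the Laplacian}
The following deduction is standard. We include it to fix normalizations.

\begin{proposition}\label{prop:gap}
With the metrics used above,
\[
\lambda_1(M_{\ell,q})\geq|\rho|^2-\frac\ell4,\qquad\lambda_1(M'_{d,q})\geq\frac{975}{4096}\,d .
\]
\end{proposition}

\begin{proof}
By strong approximation, each nonzero Laplace eigenvalue comes from an automorphic representation of $\SL_1(D)$ whose archimedean part is spherical and nontrivial. By (A1) and (A2), this part occurs in the restriction of a discrete representation of $\GL_k$. That representation is not a character, so it is cuspidal by (A3).

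In the first family, $\GL_\ell(\R)=\SL_\ell(\R)\times\R^\times$ because $\ell$ is odd. So (A4) applies. After a unitary twist we may assume $\sum_i\mu_i=0$. The eigenvalue is real and equals $|\rho|^2-\sum_i\mu_i^2$. It is therefore at least
\[
|\rho|^2-\sum_i(\operatorname{Re}\mu_i)^2\geq|\rho|^2-\ell/4 .
\]
In the second family, each of the $d$ factors contributes at least $1/4-(7/64)^2=975/4096$ to the eigenvalue.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon. On the edge-expansion of graphs. \emph{Combin. Probab. Comput.} 6, 1997.

\bibitem{Badulescu} A. I. Badulescu. Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations. \emph{Invent. Math.} 172, 2008.

\bibitem{Benson} B. Benson. Sturm--Liouville estimates for the spectrum and Cheeger constant. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot. Volume et entropie minimale des espaces localement sym\'etriques. \emph{Invent. Math.} 103, 1991.

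\bibitem{BB} V. Blomer and F. Brumley. On the Ramanujan conjecture over number fields. \emph{Ann. of Math.} 174, 2011.

\bibitem{Bollobas} B. Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9, 1988.

\bibitem{Brasco} L. Brasco. On principal frequencies and isoperimetric ratios in convex sets. \emph{Ann. Fac. Sci. Toulouse Math.} 29, 2020.

\bibitem{BZ} R. Brooks and A. Zuk. On the asymptotic isoperimetric constants for Riemann surfaces and graphs. \emph{J. Differential Geom.} 62, 2002.

\bibitem{BCP} T. Budzinski, N. Curien and B. Petri. On Cheeger constants of hyperbolic surfaces. arXiv:2207.00469.

\bibitem{Buser} P. Buser. A note on the isoperimetric constant. \emph{Ann. Sci. \'Ecole Norm. Sup.} 15, 1982.

\bibitem{Cheeger} J. Cheeger. A lower bound for the smallest eigenvalue of the Laplacian. In \emph{Problems in Analysis}, Princeton University Press, 1970.

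\bibitem{Cheng} S.-Y. Cheng. Eigenvalue comparison theorems and its geometric applications. \emph{Math. Z.} 143, 1975.

\bibitem{CGHV} E. Cs\'oka, B. Gerencs\'er, V. Harangi and B. Vir\'ag. Invariant Gaussian processes and independent sets on regular graphs of large girth. \emph{Random Structures Algorithms} 47, 2015.

\bibitem{DCELU} M. D'Achille, N. Curien, N. Enriquez, R. Lyons and M. \"Unel. Ideal Poisson--Voronoi tessellations on hyperbolic spaces. arXiv:2303.16831.

\bibitem{DPM} N. De Ponti and A. Mondino. Sharp Cheeger--Buser type inequalities in $\mathsf{RCD}(K,\infty)$ spaces. arXiv:1902.03835.

\bibitem{Gaspers} S. Gaspers. Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms. arXiv:2611.05146.

\bibitem{GW} M. X. Goemans and D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM} 42, 1995.

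\bibitem{Gromov} M. Gromov. \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}. Birkh\"auser, 1999.

\bibitem{HK} E. Heintze and H. Karcher. A general comparison theorem with applications to volume estimates for submanifolds. \emph{Ann. Sci. \'Ecole Norm. Sup.} 11, 1978.

\bibitem{HM} W. Hide and M. Magee. Near optimal spectral gaps for hyperbolic surfaces. \emph{Ann. of Math.} 198, 2023.

\bibitem{HS} K. Hiraga and H. Saito. On $L$-packets for inner forms of $SL_n$. \emph{Mem. Amer. Math. Soc.} 215, 2012.

\bibitem{JL} H. Jacquet and R. P. Langlands. \emph{Automorphic Forms on $GL(2)$}. Lecture Notes in Mathematics 114, Springer, 1970.

\bibitem{Ledoux} M. Ledoux. Spectral gap, logarithmic Sobolev constant, and geometric bounds. In \emph{Surveys in Differential Geometry} IX, 2004.

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak. On Selberg's eigenvalue conjecture. \emph{Geom. Funct. Anal.} 5, 1995.

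\bibitem{Lyons} R. Lyons. Factors of IID on trees. \emph{Combin. Probab. Comput.} 26, 2017.

\bibitem{Matei} A.-M. Matei. First eigenvalue for the $p$-Laplace operator. \emph{Nonlinear Anal.} 39, 2000.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger. Le spectre r\'esiduel de $GL(n)$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 22, 1989.

\bibitem{Morgan} F. Morgan. Regularity of isoperimetric hypersurfaces in Riemannian manifolds. \emph{Trans. Amer. Math. Soc.} 355, 2003.

\bibitem{Parini} E. Parini. Reverse Cheeger inequality for planar convex sets. \emph{J. Convex Anal.} 24, 2017.

\end{thebibliography}

\end{document}
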